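\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\h}{\mathbf h}
\newcommand{\bk}{\boldsymbol\kappa}
\newcommand{\bx}{\boldsymbol\xi}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Badly Approximable Points with a Given Constant]{The Dimension of Badly Approximable Points with a Given Constant on Manifolds}
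\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a nondegenerate submanifold of $\R^n$, $n\geq2$, and let $w$ be a weight. We consider the points $y\in M$ satisfying $q\max_i\langle qy_i\rangle^{1/w_i}\geq\kappa$ for all large integers $q$. We show that, as $\kappa\to0$, their Hausdorff and packing dimensions are both
\[
\dim M-\frac{2^n\kappa}{(1+\max_iw_i)\,\zeta(n+1)}+o(\kappa).
\]
This extends the formulas of Hensley and Simmons to manifolds and to arbitrary weights, and gives a sharp quantitative answer to Davenport's problem. For finitely many weights, no two of which differ by a permutation, we show that the codimensions add to first order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary of the results}

Badly approximable points have full dimension on nondegenerate analytic manifolds. They form an increasing union of sets on which the approximation constant is at least $\kappa$. This article determines how fast the dimension of these sets approaches that of the manifold as $\kappa\to0$.

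We find that the codimension is asymptotic to an explicit multiple of $\kappa$ which does not depend on the manifold (Theorem~\ref{thm:A}). The manifold may have any dimension and codimension, and it need only be finitely smooth. We also treat intersections over several weights, which are the subject of Schmidt's conjecture (Theorem~\ref{thm:B}). Section~\ref{sec:app} contains applications to analytic manifolds, including the Veronese curve, and to prescribing several approximation constants at once.

\subsection{Historical context}

Jarn\'ik \cite{Jar} proved that badly approximable numbers have full dimension. Kurzweil \cite{Kur} showed that the numbers with constant at least $\kappa$ have codimension comparable to $\kappa$, and Hensley \cite{Hen} found the asymptotic value $6\kappa/\pi^2$.

In $\R^n$, upper and lower bounds of different orders were given by Broderick and Kleinbock \cite{BK} and by Weil \cite{Wei}. Simmons \cite{Sim} then obtained the first order term for equal weights, also for systems of linear forms. His theorem is the closest predecessor of ours. For general weights, Kleinbock and Mirzadeh \cite{KMi} bounded the codimension from below by a multiple of $\kappa/\log(1/\kappa)$.

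On manifolds, and for intersections over different weights, even the existence of badly approximable points was open for decades. Schmidt's conjecture on intersections was proved by Badziahin, Pollington and Velani \cite{BPV}. Davenport's problem on planar curves was solved by Badziahin and Velani \cite{BV14}. Beresnevich \cite{Ber} established full dimension for finite intersections on all nondegenerate analytic manifolds, and Yang \cite{Yan} treated finitely smooth curves. The winning property was proved for analytic curves by Beresnevich, Nesharim and Yang \cite{BNY}, and recently for analytic manifolds by Datta and Shao \cite{DS}.

The constructions in these works do not track the sharp relation between the constant and the dimension. We are not aware of a published result that gives even the order of magnitude of the codimension on a nondegenerate curve.

\section{Main Results}

\subsection{Preliminary Notions}

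Throughout, $n\geq2$, and $\langle t\rangle$ is the distance from $t$ to $\Z$. We write $\dim_H$ and $\dim_P$ for Hausdorff and packing dimension, and $|A|$ for Lebesgue measure. A \textbf{weight} is a vector $w\in\R^n$ with positive entries summing to $1$. For $\kappa>0$, let
\[
\Bad(w,\kappa)=\Big\{y\in\R^n:\ q\max_i\langle qy_i\rangle^{1/w_i}\geq\kappa\text{ for all but finitely many }q\in\N\Big\}.
\]
Let $\ell\geq2$. A non-empty $C^\ell$ submanifold $M\subset\R^n$ is \textbf{$\ell$-nondegenerate} if, at every point, the partial derivatives of orders $1,\dots,\ell$ of a local parametrization span $\R^n$. Open subsets of $\R^n$ are included.

\subsection{One Weight}

\begin{maintheorem}\label{thm:A}
Let $M\subset\R^n$ be an $\ell$-nondegenerate manifold of dimension $d$ and let $w$ be a weight. As $\kappa\to0$, the Hausdorff and packing dimensions of $M\cap\Bad(w,\kappa)$ are both
\[
d-\frac{2^n}{(1+\max_iw_i)\,\zeta(n+1)}\,\kappa+o(\kappa).
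\]
The error term is uniform over all such $M$ with given $d$ and $\ell$.
\end{maintheorem}

In particular, the formula holds in every non-empty open subset of $M$. For $M=\R^n$ and equal weights it is Simmons' formula.

\subsection{Several Weights}

For a finite set $\W$ of weights and positive numbers $\bk=(\kappa_w)_{w\in\W}$, put
\[
\gamma(\bk)=\frac{2^n}{\zeta(n+1)}\sum_{w\in\W}\frac{\kappa_w}{1+\max_iw_i},
\qquad
\Bad(\bk)=\bigcap_{w\in\W}\Bad(w,\kappa_w).
\]
We call $\W$ \textbf{separated} if no two of its elements differ by a permutation of the coordinates. Theorem~\ref{thm:A} is the case of a single weight in the following result.

\begin{maintheorem}\label{thm:B}
Given $\W$, $d$, $\ell$ and $\eta>0$, there is $\kappa_0>0$ with the following property. Let $M\subset\R^n$ be an $\ell$-nondegenerate manifold of dimension $d$, and let $0<\kappa_w<\kappa_0$ for all $w\in\W$.
\begin{enumerate}
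\item[(i)] We have $\dim_H(M\cap\Bad(\bk))\geq d-(1+\eta)\gamma(\bk)$.
\item[(ii)] If $\W$ is separated, then $\dim_P(M\cap\Bad(\bk))\leq d-(1-\eta)\gamma(\bk)$.
\end{enumerate}
\end{maintheorem}

\subsection{Organization and Overview of the Proof}

We foliate $M$ by curves and divide the logarithmic scales into windows of length $L$, with $\log(1/\kappa)\ll L\ll1/\kappa$. Within one window, a short arc may be replaced by its tangent segment. For a segment of moderate height, rational points exclude a proportion $(1+o(1))\gamma L$ of the segment during the window. A contraction inequality shows that segments of large height are too rare to change this rate, even after we condition on survival. Section~\ref{sec:dim} states these two facts and deduces Theorem~\ref{thm:B}.

The height function is built in Sections~\ref{sec:linear} and~\ref{sec:height} by the method of Eskin, Margulis and Mozes \cite{EMM}. It is summed over translates by the centralizer of the copy of $\SL(2,\R)$ tangent to the curve. The use of an auxiliary diagonal group at all scales goes back to \cite{Yan,BNY}, and height functions modified along the centralizer appear in the work of Shah and Yang \cite{SY26}. In Section~\ref{sec:manifold} we transfer the contraction inequality to $M$. Iterating such an inequality along a curve by means of tangent segments is a technique of Khalil \cite{Kha}.

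Subspaces defined over real number fields obstruct equidistribution along lines; see \cite{SY26}. Our height function includes the heights of all these subspaces, so that one inequality rules out both escape of mass and concentration on closed orbits. Ratner's theorem then gives equidistribution in Section~\ref{sec:equi}.

In Section~\ref{sec:window} we compute the excluded proportion. After a change of coordinates depending on $\kappa$, the computation involves only a fixed test function. For this reason no rate of equidistribution is needed.

\section{Applications}\label{sec:app}

We record two consequences of the main theorems.

\begin{corollary}
Theorems~\ref{thm:A} and~\ref{thm:B} hold for every connected analytic submanifold of $\R^n$ that lies in no affine hyperplane. In particular, the real numbers $x$ such that
\[
q\,\max\{\langle qx\rangle,\langle qx^2\rangle,\dots,\langle qx^n\rangle\}^n\geq\kappa\quad\text{for all large }q
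\]
form a set of Hausdorff dimension $1-\dfrac{n2^n}{(n+1)\zeta(n+1)}\,\kappa+o(\kappa)$.
\end{corollary}

\begin{proof}
Such a manifold is $n$-nondegenerate outside a proper analytic subset, and that subset has packing dimension at most $d-1$.
\end{proof}

Write $\mathcal L_w(y)=\liminf_{q\to\infty}q\max_i\langle qy_i\rangle^{1/w_i}$.

\begin{corollary}
Let $M$ be as in Theorem~\ref{thm:B}, let $\W$ be separated and let $0<\delta<1$. Suppose that $\kappa\to0$ and $\kappa_w\in[\delta\kappa,\kappa]$ for all $w$. Then the set of $y\in M$ with $\kappa_w\leq\mathcal L_w(y)\leq(1+\delta)\kappa_w$ for every $w\in\W$ has Hausdorff dimension $d-\gamma(\bk)+o(\kappa)$.
\end{corollary}

\begin{proof}
The set lies in $\Bad((1-\eta)\bk)$ for every $\eta\in(0,1)$, which gives the upper bound. For the lower bound, remove from $M\cap\Bad(\bk)$ the sets obtained by multiplying one $\kappa_w$ by $1+\delta$. By Theorem~\ref{thm:B}, each of them has strictly smaller dimension when $\kappa$ is small.
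\end{proof}

\section{Contraction and Dimension}\label{sec:dim}

In this section we set up the dynamics, state the two main estimates (Propositions~\ref{prop:contraction} and~\ref{prop:window}), and deduce Theorem~\ref{thm:B} from them.

Let $\kappa=\max_w\kappa_w$ and $\gamma=\gamma(\bk)$, so that $\kappa\leq\gamma=O(\kappa)$. We may assume that $\kappa_w\geq\kappa^2$ for all $w$. Indeed, we can raise the smaller constants to $\kappa^2$ in (i) and discard them in (ii), and this changes $\gamma$ by $O(\kappa^2)$. We fix $0<\eta<1/10$ and prove the theorem with $9\eta$ in place of $\eta$.

The constants $C,c>0$ depend only on $\W,d,\ell$, while $C_\varphi,c_\varphi$ may also depend on a chart $\varphi$. ``Small $\kappa$'' means small in terms of $\eta,\W,d,\ell$ only. ``Large $j$'' may depend on all the data.

Let $L$ be the least number with $L\geq(\log(1/\kappa))^3$ and $e^L\in\N$. As $\kappa\to0$,
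\begin{equation}\label{eq:L}
\log(1/\kappa)=o(\sqrt L),\qquad \gamma L\to0.
\end{equation}

\subsection{The flows}

Put $N=n+1$, $G=\SL(N,\R)$, $\Gamma=\SL(N,\Z)$ and $X=G/\Gamma$. Vectors are written $(q,y)=(q,y_1,\dots,y_n)$ in the basis $e_0,\dots,e_n$. When working with one weight, we omit it from the notation and order the coordinates so that $w_1\geq\dots\geq w_n$. Let $\nu=1/(1+w_1)$ and
\[
g_s=\diag(e^{-\nu s},e^{\nu w_1s},\dots,e^{\nu w_ns}),\qquad
u(y)(q,p)=(q,p+qy),\qquad u_r=u(r,0,\dots,0).
\]
Then $g_su_rg_{-s}=u_{e^sr}$. On tuples $\h=(h^w)\in G^{\W}$, the element $u_r$ acts diagonally, and $g_s$ acts in each factor by the flow of the corresponding weight.

Let $\Xi$ be the set of $\xi\in[-2,2]^n$ such that $\xi_1=0$ and $\xi_i=0$ whenever $w_i<w_1$. For $\xi\in\Xi$ define
\[
\Omega(\kappa',\xi)=\{(q,y):q>0,\ |y_i+\xi_iy_1|<(\kappa'/q)^{w_i}\text{ for }1\leq i\leq n\}.
\]
This set is $g_s$-invariant. The \textbf{time} of a vector with $q>0$ is $t(q,y)=(1+w_1)\log q$.

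\subsection{Charts and cells}

Let $\varphi$ be a local parametrization of $M$. Suppose $\nabla\varphi_i(x)=0$. By nondegeneracy, $x$ is a regular zero of some partial derivative of $\varphi_i$ of order less than $\ell$. Such points therefore lie in countably many $C^1$ hypersurfaces, and we may ignore them.

Near any other point we make a linear change of variables so that $\partial_1\varphi_i\neq0$ for all $i$. Changing the signs of the $\varphi_i$, we assume $\partial_1\varphi_i>0$. For each weight we order the coordinates so that, on a small closed cube $B$ centered at the point,
\[
0<\partial_1\varphi_i\leq2\,\partial_1\varphi_1\qquad\text{whenever }w_i=w_1.
\]
We also take $B$ small enough for the result quoted at the start of Section~\ref{sec:manifold} to apply. Set $\lambda=\partial_1\varphi_1$. Let $p(x)\in G$ replace $y_i$ by $y_i-(\partial_1\varphi_i(x)/\lambda(x))y_1$ for $i\geq2$, and define
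\[
P(x)=g_{-\log\lambda(x)}\,p(x),\qquad \Lambda_s(x)=g_sP(x)u(\varphi(x)).
\]
These choices give $P(x)u(\delta\,\partial_1\varphi(x))P(x)^{-1}=u_\delta$.

A vector $v\in\Z^N$ is a \textbf{$\kappa'$-solution at $x$} if $u(\varphi(x))v\in\Omega(\kappa',0)$. Thus $\varphi(x)\in\Bad(w,\kappa')$ exactly when there are finitely many $\kappa'$-solutions at $x$.

Write $x=(x_1,x')$. A \textbf{cell of generation $j$} is a segment
\[
J=[ke^{-jL},(k+1)e^{-jL}]\times\{x'\}\subset B,\qquad k\in\Z.
\]
We parametrize it affinely and increasingly by $x_J(r)$, $r\in[0,1]$, and put $h_J=\Lambda_{jL}(x_J(0))$. Let $\xi_J\in\Xi$ have entries $\partial_1\varphi_i/\lambda$, evaluated at $x_J(0)$, for those $i\geq2$ with $w_i=w_1$. The corresponding tuples over $\W$ are $\h_J$ and $\bx_J$.

With $x=x_J(r)$, $x_0=x_J(0)$ and $\delta=re^{-jL}$, Taylor's formula gives
\[
P(x)u(\varphi(x))=P(x)P(x_0)^{-1}\,u(O(\delta^2))\,u_\delta\,P(x_0)u(\varphi(x_0)).
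\]
For $s\geq0$, conjugation by $g_s$ does not enlarge any entry of $P(x)P(x_0)^{-1}-I$, and it enlarges the argument of $u$ by at most $e^s$. Hence, for $0\leq s\leq L$,
\begin{equation}\label{eq:tangent}
\Lambda_{jL+s}(x_J(r))=E\,g_su_rh_J,\qquad E\text{ lower triangular},\quad\norm{E-I}\leq C_\varphi e^{s-jL}.
\end{equation}

\begin{lemma}\label{lem:compare}
Let $\kappa$ be small, let $J$ be a cell of large generation, and let $\kappa'\in[\kappa^2/2,2\kappa]$. Suppose $v\in\Z^N$ has $t=t(h_Jv)\in[0,3L]$, and $r,r'\in[0,1]$ satisfy $|r-r'|\leq\kappa^3e^{-t}$.
\begin{enumerate}
\item If $u_rh_Jv\in\Omega(\kappa',\xi_J)$, then $v$ is a $(1+\eta)\kappa'$-solution at $x_J(r')$.
\item If $v$ is a $\kappa'$-solution at $x_J(r')$, then $u_rh_Jv\in\Omega((1+\eta)\kappa',\xi_J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be the first coordinate of $h_Jv$. Passing from $u_rh_Jv$ to $u_{r'}h_Jv$ changes $y_i+\xi_iy_1$ by at most $2\kappa^3q^{-w_i}$. For small $\kappa$, this is absorbed by multiplying the constant by $\sqrt{1+\eta}$.

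Let $x=x_J(r')$ and $s=jL-\log\lambda(x)$. Then $g_su(\varphi(x))=(g_sp(x)^{-1}g_{-s})\Lambda_{jL}(x)$. As $j\to\infty$, the matrix in parentheses differs by $o(1)$ from the shear $y_i\mapsto y_i+(\xi_J)_iy_1$. By \eqref{eq:tangent}, $v$ is a $\kappa''$-solution at $x$ if and only if $E'u_{r'}h_Jv\in\Omega(\kappa'',\xi_J)$, where $E'$ is lower triangular and tends uniformly to $I$.

The part of $\Omega(\kappa'',\xi)$ with time in $[-1,3L+1]$ is bounded. It has positive distance from the complement of $\Omega(\sqrt{1+\eta}\,\kappa'',\xi)$, uniformly for $\xi\in\Xi$ and $\kappa''\in[\kappa^2/2,3\kappa]$. So for large $j$, the matrix $E'$ is absorbed by a second factor $\sqrt{1+\eta}$.
\end{proof}

\subsection{The two main estimates}

In Section~\ref{sec:height} we construct continuous functions $F_R:G^{\W}\to(0,\infty)$ for $R\geq0$. They are non-decreasing in $R$ and depend only on $\W,d,\ell$.

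\begin{proposition}\label{prop:contraction}
There is $\beta>0$, depending only on $\W,d,\ell$, such that the following holds for small $\kappa$ and large $j$. Let $Y_j$ be the function equal to $F_{\beta jL}(\h_J)$ on each cell $J$ of generation $j$. There is a function $Z_j\geq0$, constant on these cells, such that on each of them
\[
\int_0^1Y_{j+1}(x_J(r))\,dr\leq e^{-cL}(Y_j+Z_j)+C,
\]
and such that $\int Z_j\,dx\leq C_\varphi e^{-\beta jL/2}$.
\end{proposition}

For $0<b_1<b_2$, let $\E(\h,\bk',\bx;b_1,b_2)$ be the set of $r\in[0,1]$ for which there are $w\in\W$ and a primitive $v\in\Z^N$ with
\[
u_rh^wv\in\Omega^w(\kappa'_w,\xi^w),\qquad b_1L\leq t(h^wv)\leq b_2L.
\]

\begin{proposition}\label{prop:window}
Fix $0<b_1<b_2$. Let $\kappa\to0$. Uniformly over $\kappa'_w\in[\kappa^2/2,2\kappa]$, $\xi^w\in\Xi^w$ and $\h$ with $F_{L^2}(\h)\leq e^{\sqrt L}$, we have
\[
|\E(\h,\bk',\bx;b_1,b_2)|\leq(b_2-b_1)L\,\gamma(\bk')+o(\kappa L).
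\]
If $\W$ is separated, then equality holds.
\end{proposition}

We call a cell of generation $j$ \textbf{low} if $Y_j\leq e^{\sqrt L}$ on it. For large $j$, Proposition~\ref{prop:window} applies to $\h_J$ for every low cell $J$.

\subsection{Proof of Theorem~\ref{thm:B}(ii)}

For $Q\in\N$, let $S_Q$ be the set of $x\in\frac12B$ that have no $\kappa_w$-solution with $q\geq Q$, for any $w$. It suffices to bound the upper box dimension of $S_Q$.

Take $j_0$ large and let $A_{j_0}$ be the union of the cells of generation $j_0$. It contains a neighborhood of $\frac12B$. We obtain $A_{j+1}$ from $A_j$ by deleting, in each cell $J$ of $A_j$, the cells of generation $j+1$ that meet $x_J(\E_J)$, where
\[
\E_J=\E\big(\h_J,(1+\eta)^{-2}\bk,\bx_J;\eta,1-\eta\big).
\]
By Proposition~\ref{prop:window}, a low cell loses a proportion at least $(1-5\eta)\gamma L$.

Let $\pi_J$ be the proportion of $J$ that remains, and put $V_j=1+e^{-\sqrt L}Y_j$. By Proposition~\ref{prop:contraction}, the average of $\mathbf 1_{A_{j+1}}V_{j+1}$ over $J$ is at most
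\[
\pi_J+e^{-cL}V_j+Ce^{-\sqrt L}+Z_j\ \leq\ e^{-(1-6\eta)\gamma L}V_j+Z_j.
\]
For low cells the last inequality follows from the bound on $\pi_J$ and \eqref{eq:L}. For the other cells it follows from $\pi_J\leq1\leq V_j/2$ and $\gamma L\to0$. We integrate over $A_j$ and iterate. Since $\gamma<\beta/2$ for small $\kappa$, we get
\begin{equation}\label{eq:survive}
|A_j|\leq\int_{A_j}V_j\,dx=O\big(e^{-(1-6\eta)\gamma jL}\big)\qquad(j\to\infty).
\end{equation}

We have $e^{-L}\leq\kappa^3e^{-(1-\eta)L}$. So by Lemma~\ref{lem:compare}, every point $x$ of a deleted cell of generation $j+1$ has a $\kappa_w/(1+\eta)$-solution, for some $w$, with
\[
jL-C_\varphi\leq(1+w_1)\log q\leq(j+1)L+C_\varphi.
\]
In particular $q\geq Q$, if $j_0$ is large. Moving $x$ by $\rho e^{-(j+1)L}$ in any direction changes $q\varphi(x)$ by at most $C_\varphi\rho q^{-w_1}$. For a small $\rho>0$ independent of $j$, the same vector is then a $\kappa_w$-solution at the new point.

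It follows that $A_j$ contains the $\rho e^{-jL}$-neighborhood of $S_Q$ for all large $j$. By \eqref{eq:survive}, the upper box dimension of $S_Q$ is at most $d-(1-6\eta)\gamma$. \qed

\subsection{Proof of Theorem~\ref{thm:B}(i)}

Put $\gamma_1=(1+9\eta)\gamma$, and take $\kappa$ so small that $\gamma_1\leq\min(\beta/8,1/2)$. By Marstrand's slicing inequality \cite[Theorem 7.7]{Mat}, it suffices to show that $\varphi^{-1}(\Bad(\bk))$ has dimension at least $1-\gamma_1$ in almost every fiber $\{x'=\text{const}\}$ of $B$.

The primitive part of a solution is a solution. If infinitely many multiples of one vector are solutions at $x$, then $\varphi(x)\in\Q^n$. Up to a countable set, it is therefore enough to consider the set $D$ of points having only finitely many primitive $\kappa_w$-solutions for each $w$.

By Proposition~\ref{prop:contraction} and the Borel--Cantelli lemma, almost every fiber satisfies $\int Z_j\,dx_1\leq e^{-\beta jL/4}$ for all large $j$. Fix such a fiber and a cell $I$ of large generation in it. The same proposition shows that the average of $Y_j$ over $I$ is eventually at most $2C$. So for every large $j_0$, the union $A_{j_0}$ of the low cells of generation $j_0$ in $I$ has length at least $|I|/2$.

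Let $\{U_i\}$ be open intervals in the fiber with $\sum|U_i|^{1-\gamma_1}<\delta$. We show that they do not cover $D$ if $\delta$ is small. We use a Cantor construction with delayed removals, as in \cite{BV11}, in which the intervals $U_i$ are removed as well. Let $A_{j+1}$ be the union of the cells of generation $j+1$ in $A_j$ with the following properties.
\begin{enumerate}
\item[(a)] The cell is low.
\item[(b)] If $j\geq j_0+2$ and $J$ is the ancestor of generation $j-2$, then no point of the cell has, for any $w$, a primitive $\kappa_w$-solution $v$ with $t(h^w_Jv)\in[(1-\eta)L,(2+\eta)L]$.
\item[(c)] The cell meets no $U_i$ with $e^{-(j+1)L}\leq|U_i|<e^{-jL}$.
\end{enumerate}

Let $m_j=|A_j|$. By Markov's inequality and Proposition~\ref{prop:contraction}, condition (a) removes length at most
\[
(e^{-cL}+Ce^{-\sqrt L})m_j+e^{-\beta jL/4}\leq\eta\gamma Lm_j+e^{-\beta jL/4}.
\]
Since $e^{-3L}\leq\kappa^3e^{-(2+\eta)L}$, Lemma~\ref{lem:compare} shows that the cells removed from $J$ by (b) lie in the image under $x_J$ of $\E(\h_J,(1+\eta)\bk,\bx_J;1-\eta,2+\eta)$. The ancestor $J$ is low, so (b) removes at most $(1+5\eta)\gamma Lm_{j-2}$. Condition (c) removes at most $3\delta e^{-\gamma_1jL}$. Altogether,
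\begin{equation}\label{eq:recursion}
m_{j+1}\geq m_j-(1+6\eta)\gamma L\,m_{\max(j-2,j_0)}-(3\delta+e^{-\beta j_0L/8})e^{-\gamma_1jL}.
\end{equation}

Choose $j_0$ large and then $\delta<e^{-j_0L}$ small, so that $3\delta+e^{-\beta j_0L/8}\leq\eta\gamma L|I|/2$. We claim that $m_{j+1}\geq e^{-\gamma_1L}m_j$ for all $j\geq j_0$. If this holds at all earlier steps, then
\[
m_{\max(j-2,j_0)}\leq e^{2\gamma_1L}m_j,\qquad m_j\geq\tfrac12|I|e^{-\gamma_1jL}.
\]
Because $\gamma L$ is small, \eqref{eq:recursion} gives $m_{j+1}\geq(1-(1+8\eta)\gamma L)m_j\geq e^{-\gamma_1L}m_j$. This proves the claim.

Hence there is an infinite nested sequence of retained cells $J_j$. By (c), their common point $x$ lies in no $U_i$. For a vector $v$ with first coordinate $q>0$,
\[
t(h_{J_j}v)=(1+w_1)\log q+\log\lambda(x_{J_j}(0))-jL.
\]
For $j_0$ large, these numbers decrease in steps of size between $(1-\eta)L$ and $(1+\eta)L$. If $q$ is large, one of them lies in $[(1-\eta)L,(2+\eta)L]$. So (b) shows that $x\in D$. Thus $D$ has positive $(1-\gamma_1)$-dimensional Hausdorff measure in the fiber. \qed

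\section{Expansion in Exterior Powers}\label{sec:linear}

This section contains the linear estimate behind the height function. It says that a decomposable vector is either expanded on average by the tangent copy of $\SL(2,\R)$, or contracted by an element of its centralizer. Define
\[
a_s=\diag(e^{-s/2},e^{s/2},1,\dots,1),\qquad z_s=g_sa_{-s},\qquad c_l=e^{2l/N}\diag(e^{-l},e^{-l},1,\dots,1).
\]
The first two entries of $z_s$ are equal. Hence both $z_s$ and $c_l$ commute with $a_s$ and $u_r$. Exterior powers of $\C^N$ carry their standard Hermitian norms.

\begin{lemma}\label{lem:linear}
There is an absolute constant $C_0$ with the following property. Let $0<\theta\leq1/2$, $T\geq0$ and $1\leq k\leq n$, and let $0\neq\omega\in\bigwedge^k\C^N$ be decomposable. Then
\begin{align}
\int_0^1\norm{a_Tu_r\omega}^{-\theta}dr&\leq C_0\norm\omega^{-\theta},\label{eq:lin1}\\
\int_0^1\norm{a_Tu_r\omega}^{-\theta}dr&\leq C_0e^{-\theta T/(8N)}\max_{l\in\{0,\pm T/16\}}\norm{c_l\omega}^{-\theta}.\label{eq:lin2}
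\end{align}
\end{lemma}

\begin{proof}
Assume $\norm\omega=1$. Write $\omega=\omega_0+\omega_1+\omega_2$, where the monomials of $\omega_i$ contain exactly $i$ of the vectors $e_0,e_1$. The components $\omega_0$ and $\omega_2$ are fixed by $a_Tu_r$. If $\omega_1=e_0\wedge A+e_1\wedge A'$, then
\[
\norm{a_Tu_r\omega}\geq\max\{\norm{\omega_0},\ \norm{\omega_2},\ e^{T/2}\norm{A'+rA}\}.
\]
Moreover $\int_0^1\norm{A'+rA}^{-\theta}dr=O(\norm{\omega_1}^{-\theta})$. This is clear if $\norm A\leq\norm{A'}/2$, and otherwise it follows from $\norm{A'+rA}\geq|r-r_0|\norm A$ for a suitable real $r_0$. This proves \eqref{eq:lin1}. It also proves \eqref{eq:lin2} when $\norm{\omega_1}\geq e^{-T/4}$.

Suppose $\norm{\omega_1}<e^{-T/4}$. We use a Pl\"ucker inequality of the kind in \cite[Section 4]{SY24}. Write $\omega$ as a wedge of orthonormal vectors, and let $\Pi$ be the Gram matrix of their projections to the plane $\C e_0+\C e_1$. Scaling that plane by $\sqrt x$ gives
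\[
\norm{\omega_0}^2+\norm{\omega_1}^2x+\norm{\omega_2}^2x^2=\det(I+(x-1)\Pi).
\]
Since $\Pi$ is Hermitian of rank at most $2$, this polynomial has only real roots. Therefore $2\norm{\omega_0}\norm{\omega_2}\leq\norm{\omega_1}^2$, and one of $\omega_0,\omega_2$ has norm at most $e^{-T/4}$.

The element $c_l$ multiplies $\omega_i$ by $e^{(2k/N-i)l}$. Take $l=-T/16$ if $\omega_2$ is the small component, and $l=T/16$ otherwise. In both cases $\norm{c_l\omega}\leq3e^{-T/(8N)}$. Now \eqref{eq:lin2} follows from \eqref{eq:lin1}, after enlarging $C_0$.
\end{proof}

\section{Height Functions over Number Fields}\label{sec:height}

We now construct the functions $F_R$. Their properties are collected in Proposition~\ref{prop:height}. We work with one weight, and for tuples we set $F_R(\h)=\sum_wF^w_R(h^w)$. Fix
\[
\alpha=\frac1{d\ell},\qquad\theta=\frac\alpha{2N}.
\]

\subsection{Twisted heights}

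Let $K\subset\R$ be a number field of degree $m\leq N$. Let $\sigma_1,\dots,\sigma_m$ be its embeddings in $\C$, with $\sigma_1$ the inclusion. Given a subspace $W\subset K^N$, let $\omega$ generate its top exterior power, and let $\mathfrak a$ be the fractional ideal generated by the coordinates of $\omega$. For $h\in G$ and $l\in\R$, define
\[
H(h,l;W)=\Big(\mathrm N(\mathfrak a)^{-1}\,\norm{c_lh\,\sigma_1\omega}\prod_{i=2}^m\norm{h\,\sigma_i\omega}\Big)^{1/m}.
\]
Note that $c_l$ acts at one place only.

By the product formula, $H$ does not depend on the choice of $\omega$, and it equals $1$ for $W=0$ and $W=K^N$. The number $H(I,0;W)$ is the usual height of $W$. It is at least $1$, and it lies below any given bound for only finitely many $W\subset K^N$ \cite{Sch}. For $K=\Q$, the number $H(h,l;W)$ is the covolume of $c_lh(W\cap\Z^N)$.

For fixed $h$ and $l$ we have
\begin{equation}\label{eq:submodular}
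H(W+W')\,H(W\cap W')\leq H(W)\,H(W').
\end{equation}
This is the product, over all places of $K$, of the standard inequality $\norm a\,\norm{a\wedge b\wedge b'}\leq\norm{a\wedge b}\,\norm{a\wedge b'}$ for decomposable vectors.

\subsection{The function $F_R$}

Let $T$ be large and $\varepsilon\in(0,1)$ small; both are chosen in the proof below. Define
\[
\Delta_{K,k}(h,l)=\max_{\dim W=k}H(h,l;W)^{-\theta},\qquad f_K=\sum_{k=0}^N\varepsilon^{k(N-k)}\Delta_{K,k}.
\]
Enumerate the fields $K\subset\R$ of degree at most $N$ as $K_1=\Q,K_2,\dots$, and set
\[
f=\sum_{i\geq1}2^{-i}f_{K_i},\qquad
F_R(h)=\sum_{\substack{i,j\in\Z\\|i|+|j|\leq R}}2^{-|i|-|j|}f(z_{iT}h,\,jT/16).
\]
The functions $f_K$ are continuous and locally bounded uniformly in $K$. So $F_R$ is continuous. It is right $\Gamma$-invariant, and we also regard it as a function on $X$.

\begin{proposition}\label{prop:height}
For suitable $T$, $\varepsilon$ and $C_1$, depending only on $w,d,\ell$, the following hold.
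\begin{enumerate}
\item If $b\in G$ is diagonal or $b=u_r$, then each summand of $F_R(bh)$ is at most $\norm{b^{-1}}^N$ times the corresponding summand of $F_R(h)$. If $\norm{b-I}\leq e^{-C_1(R+1)}$, corresponding summands agree up to a factor $2$.
\item For all $R,s\geq0$ and $h\in G$,
\[
\int_0^1F_R(g_su_rh)\,dr\leq C\big(e^{-cs}F_{R+2s}(h)+1\big).
\]
\item The function $F_0$ is proper on $X$. For $0\leq s\leq R$, the last successive minimum of $c_{s/2}z_sh\Z^N$ is at most $Ce^{s/(2N)}F_R(h)^{1/\theta}$.
\item Suppose $K$ has degree $m\geq2$, a subspace $W\subset K^N$ has dimension $N/m$, and $e_0,e_1\in h(W\otimes_K\R)$. Then $\sup_RF_R(h)=\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the first part of (1), $b$ commutes with $z_s$ and $c_l$, and $\norm{b\omega}\geq\norm{b^{-1}}^{-N}\norm\omega$. For the second part, conjugation by $z_{iT}$ or by $c_{jT/16}z_{iT}$ enlarges $b-I$ by a factor at most $e^{O(TR)}$.

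For (2), choose $D=D(T)\geq1$ so that the elements $(a_Tu_r)^{\pm1}$, $r\in[0,1]$, have norm at most $D$ on all exterior powers. Fix $K$, $h$, $l$ and $1\leq k\leq n$. Let $W$ minimize $H(h,l;\cdot)$ in dimension $k$.

Suppose first that every other $W'$ of dimension $k$ has $H(W')\geq D^2H(W)$. Then $W$ is also a minimizer at $a_Tu_rh$ for all $r\in[0,1]$. We apply H\"older's inequality to the $m$ factors of $H$, using \eqref{eq:lin2} for the first and \eqref{eq:lin1} for the others. With $\varrho=e^{-\theta T/(8N^2)}$, this gives
\[
\int_0^1\Delta_{K,k}(a_Tu_rh,l)\,dr\leq C_0\varrho\sum_{l'\in\{l,\,l\pm T/16\}}\Delta_{K,k}(h,l').
\]
Otherwise, \eqref{eq:submodular} gives $\Delta_{K,k}\leq D^\theta(\Delta_{K,k+i}\Delta_{K,k-i})^{1/2}$ at $(h,l)$ for some $i\geq1$. The exponent $k(N-k)$ exceeds the mean of the exponents at $k+i$ and $k-i$ by $i^2$. Hence, for all $r\in[0,1]$,
\[
\varepsilon^{k(N-k)}\Delta_{K,k}(a_Tu_rh,l)\leq D\varepsilon f_K(h,l).
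\]

Choose $\varepsilon=\varrho/(nD)$. Summing over $k$ and $K$, we obtain
\[
\int_0^1f(a_Tu_rh,l)\,dr\leq(C_0+1)\varrho\sum_{l'\in\{l,\,l\pm T/16\}}f(h,l')+2.
\]
Since $z_{iT}g_Tu_r=a_Tu_rz_{(i+1)T}$, it follows that
\begin{equation}\label{eq:onestep}
\int_0^1F_R(g_Tu_rh)\,dr\leq12(C_0+1)\varrho\,F_{R+2}(h)+18.
\end{equation}
We now fix $T$ so that
\[
e^T\in\N,\qquad\theta T\geq16N,\qquad 12(C_0+1)2^N\varrho\leq1/2.
\]

Let $I(R,k)=\int_0^1F_R(g_{kT}u_rh)\,dr$. Divide $[0,1]$ into intervals of length $e^{-kT}$. On the interval with left endpoint $r_0$, apply \eqref{eq:onestep} to $g_{kT}u_{r_0}h$. By (1), we have $F_{R+2}(g_{kT}u_{r_0}h)\leq2^NF_{R+2}(g_{kT}u_rh)$ for every $r$ in that interval. Thus
\[
I(R,k+1)\leq\tfrac12I(R+2,k)+18.
\]
Iterating proves (2) for $s\in T\N$, and (1) extends it to all $s$.

For (3), properness is Mahler's criterion. By Minkowski's second theorem, the last minimum of a unimodular lattice is at most a constant divided by the least covolume of a sublattice of rank $n$. The summand with $i=\lfloor s/T\rfloor$ and $j=\lfloor8s/T\rfloor$ therefore bounds the last minimum by $C(2^{9s/T}F_R(h))^{1/\theta}$. Since $\theta T\geq16N$, this gives (3).

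In (4), the vector $h\sigma_1\omega$ is divisible by $e_0\wedge e_1$. So for $l\geq0$,
\[
H(h,l;W)=e^{(2/m-2)l/m}H(h,0;W)\leq e^{-l/N}H(h,0;W).
\]
Hence $f(h,jT/16)$ is at least a positive multiple of $e^j$, and the sum over $j$ diverges.
\end{proof}

\section{Contraction Along the Manifold}\label{sec:manifold}

The aim of this section is to prove Proposition~\ref{prop:contraction}. The tangent approximation controls $F_R$ only when $R$ is a small multiple of the time. We bound the terms near this cutoff by quantitative nondivergence.

\subsection{Quantitative nondivergence}

A function $\psi$ is \textbf{$(A,\alpha)$-good} on an open set if, for every ball $B'$ in that set and every $\delta>0$,
\[
|\{x\in B':|\psi(x)|<\delta\}|\leq A\big(\delta/\sup\nolimits_{B'}|\psi|\big)^\alpha|B'|.
\]
We need two results of Kleinbock and Margulis. By \cite[Proposition 3.4]{KM}, all linear combinations of $1,\varphi_1,\dots,\varphi_n$ are $(C_\varphi,\alpha)$-good on some neighborhood of any given point. We take the cube $B$ inside an open ball $B_0$ on which this holds. The second result is the following.

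\begin{theorem}[{\cite[Theorem 4.1]{KM}}]\label{thm:KM}
Let $\mathcal S$ be a partially ordered set whose chains have at most $n$ elements, and let $B'\subset\R^d$ be a ball. For $W\in\mathcal S$, let $\psi_W\geq0$ be continuous and $(A,\alpha)$-good on $3^nB'$, with $\sup_{B'}\psi_W\geq1$. Assume that at each point only finitely many $\psi_W$ are less than $1$. Let $0<\delta\leq1$. Then, outside a set of measure $O_{d,n}(A\delta^\alpha|B'|)$, every $x\in B'$ admits a possibly empty chain in $\mathcal S$ such that:
\begin{enumerate}
\item $\delta\leq\psi_W(x)\leq1$ for every $W$ in the chain;
\item $\psi_W(x)\geq1$ for every other $W$ that is comparable with all members of the chain.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:global}
If $\beta>0$ is small in terms of $w,d,\ell$, then for all large $s$ and all $|i|+|j|\leq3\beta s$,
\[
\int_Bf(z_{iT}\Lambda_s(x),jT/16)\,dx\leq C_\varphi.
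\]
\end{lemma}

\begin{proof}
Cover $B$, with bounded overlap, by balls $B'$ of radius $\rho=e^{-4C_1\beta s}$ centered in $B$. Fix one of them, with center $x^*$. On $B'$, the matrix $\Lambda_s(x)$ differs from $g_sP(x^*)u(\varphi(x))$ by a left factor within $C_\varphi\rho$ of $I$. By Proposition~\ref{prop:height}(1), we may replace the former by the latter. Fix $K$, and for subspaces $W\subset K^N$ put
\[
\psi_W(x)=H\big(z_{iT}g_sP(x^*)u(\varphi(x)),\,jT/16;\,W\big).
\]
We verify the hypotheses of Theorem~\ref{thm:KM} for the proper non-zero subspaces.

On each exterior power, $u(y)$ is affine in $y$. So $\psi_W$ is a constant multiple of the geometric mean of $m$ functions, each of which is $(C_\varphi,\alpha)$-good. If this mean is less than $\delta$ times its supremum on a ball, then some factor is less than $\delta$ times its own supremum there. Hence $\psi_W$ is $(NC_\varphi,\alpha)$-good.

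Let $\omega\in\bigwedge^k\C^N$ with $1\leq k\leq n$. Write $\omega=e_0\wedge\omega'+\omega''$, where $\omega'$ and $\omega''$ do not involve $e_0$. The part of $u(\varphi(x))\omega$ not involving $e_0$ is $\varphi(x)\wedge\omega'+\omega''$. Since $\varphi(B_0)$ lies in no affine hyperplane, this part vanishes on $B_0$ only if $\omega=0$. By compactness, its supremum on $B_0$ is at least $c_\varphi\norm\omega$. By goodness, its supremum on $B'$ is at least $c_\varphi\rho^{d/\alpha}\norm\omega$.

The element $g_s$ expands this part by at least $e^{\nu w_ns}$. The matrix $g_sP(x^*)g_{-s}$ and its inverse are bounded, and $z_{iT}$ and $c_{jT/16}$ distort norms by $e^{O(\beta s)}$. By goodness, $B'$ contains a point at which all $m$ factors of $\psi_W$ exceed a fixed fraction of their suprema. Therefore
\[
\sup_{B'}\psi_W\geq c_\varphi e^{(\nu w_n-C\beta)s}H(I,0;W)\geq1
\]
when $\beta$ is small and $s$ is large, uniformly in $K$ and $W$.

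Now let $x$ admit a chain as in Theorem~\ref{thm:KM}. Extend it to $0=W_0\subset\dots\subset W_k=K^N$. For any subspace $W$, put $V_a=W\cap W_a$. The space $V_a+W_{a-1}$ is comparable with the whole chain. So \eqref{eq:submodular} gives, at $x$,
\[
\delta\,\psi_{V_{a-1}}\leq\psi_{V_a+W_{a-1}}\psi_{V_{a-1}}\leq\psi_{V_a}\psi_{W_{a-1}}\leq\psi_{V_a}.
\]
Hence $\psi_W(x)\geq\delta^N$ for all $W$. Since $\theta N=\alpha/2$, we conclude that
\[
|\{x\in B':\max_W\psi_W(x)^{-\theta}>t\}|\leq C_\varphi t^{-2}|B'|\qquad(t\geq1).
\]
We integrate in $t$ and sum over $K$ and $B'$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:contraction}}

Choose $\beta$ so that Lemma~\ref{lem:global} holds and $3C_1\beta<1$, for every $w\in\W$. On a cell $J$ of generation $j$, define
\[
Z_j=F_{3\beta jL}(\h_J)-F_{\beta jL}(\h_J).
\]
For large $j$, the matrix $E$ in \eqref{eq:tangent} changes each summand of $F_{3\beta jL}$ by a factor of at most $2$. Also $\beta(j+1)L+2L\leq3\beta jL$.

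Suppose $x_J(r)$ lies in the cell of generation $j+1$ with left endpoint $x_J(r_0)$. Then $g_Lu_{r_0}=u_{r'}g_Lu_r$ with $|r'|\leq1$. By \eqref{eq:tangent} and Proposition~\ref{prop:height}(1),
\[
Y_{j+1}(x_J(r))\leq2^{N+1}F_{\beta(j+1)L}(g_Lu_r\h_J).
\]
Proposition~\ref{prop:height}(2) bounds the average of the right side by $C(e^{-cL}(Y_j+Z_j)+1)$. Since $L$ is large, this gives the first assertion after decreasing $c$.

Similarly, each summand of $Z_j$ is at most $2^{N+1}$ times the same summand evaluated at $\Lambda_{jL}(x)$, for any $x\in J$. Lemma~\ref{lem:global} gives
\[
\int Z_j\,dx\leq C_\varphi\sum_{k>\beta jL}k2^{-k}\leq C_\varphi e^{-\beta jL/2}.\qquad\qed
\]

\section{Equidistribution of Low Segments}\label{sec:equi}

We show that a subexponential bound on the height forces joint equidistribution on average. Measures invariant under groups like the one generated by $g_s$ and $u_r$ were studied by Einsiedler and Shi \cite{ES}. We give the argument needed here in full.

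\begin{proposition}\label{prop:equi}
Let $\W$ be separated and fix $0<b_1<b_2$. Let $L_i\to\infty$, and let $\h_i\in G^{\W}$ satisfy $F_{L_i^2}(\h_i)\leq e^{o(L_i)}$. Let $\mathcal J_i\subset[b_1L_i,b_2L_i]$ be sets of consecutive integers with $\#\mathcal J_i\to\infty$. Then the measures
\[
\frac1{\#\mathcal J_i}\sum_{j\in\mathcal J_i}\int_0^1\delta_{g_ju_r\h_i\Gamma^{\W}}\,dr
\]
converge to the Haar probability measure on $X^{\W}$.
\end{proposition}

\begin{proof}
Let $\mu$ be a weak-$*$ limit along a subsequence. By Proposition~\ref{prop:height}(2), for each fixed $R$ the integral of $F_R$ is eventually at most $2C$. As $F_0$ is proper, $\mu$ is a probability measure. Moreover $\sup_RF_R<\infty$ holds $\mu$-almost everywhere. The measure $\mu$ is invariant under $g_1$. It is invariant under $U=\{u_r\}$ because $u_{r'}g_ju_r=g_ju_{r+r'e^{-j}}$.

For a point $\h\Gamma^{\W}$, let $\mathfrak h$ be the Lie algebra of the smallest algebraic $\Q$-subgroup containing $\h^{-1}U\h$. If $\mathfrak h$ is the whole Lie algebra, then the $U$-orbit of the point is equidistributed in $X^{\W}$. This is Ratner's theorem \cite{Rat} together with \cite[Proposition 3.2]{Sha}. It therefore suffices to show that $\mathfrak h$ is everything for $\mu$-almost every point.

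\emph{Step 1: invariance.} Since $g_s$ normalizes $U$, the map $\h\Gamma^{\W}\mapsto\mathrm{Ad}(\h)\mathfrak h_\R$ is equivariant under $g_s$. It pushes $\mu$ to an $\mathrm{Ad}(g_1)$-invariant measure on a union of Grassmannians. Every orbit there converges, because $\mathrm{Ad}(g_1)$ is diagonalizable with positive eigenvalues. By Poincar\'e recurrence, $\mathrm{Ad}(\h)\mathfrak h_\R$ is almost surely fixed by $g_1$, and hence by all $g_s$. Fix such a point which is also recurrent under $g_1$ and $g_{-1}$, and at which $\sup_RF_R<\infty$.

\emph{Step 2: irreducibility in one factor.} Fix $w$, put $h=h^w$, and write $g_s=\exp(sA_w)$ in this factor. Let $\mathfrak h^w\neq0$ be the projection of $\mathfrak h$, and let $\mathfrak l$ be its normalizer in $\mathfrak{sl}_N(\Q)$. Then $\mathfrak l'=h\mathfrak l_\R h^{-1}$ contains $A_w$ and the generator of $U$.

Suppose $\mathfrak l$ preserves a proper non-zero subspace $W\subset\Q^N$. Then $hW_\R$ is $g_s$-invariant. The flow multiplies its covolume by $e^{\chi s}$, where $\chi/\nu$ is the sum of a proper non-empty subfamily of $(-1,w_1,\dots,w_n)$. Such a sum is non-zero. So the orbit diverges in one time direction, contrary to recurrence.

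Hence the commutant $\mathcal D$ of $\mathfrak l$ in $M_N(\Q)$ is a division algebra. Every element of $h\mathcal Dh^{-1}$ commutes with $A_w$, so it preserves the eigenline $\R e_0$. The eigenvalue on this line defines an embedding $\sigma:\mathcal D\to\R$. Its image $K$ is a number field, whose degree $m$ divides $N$. The space
\[
W=\{v\in K^N:Av=\sigma(A)v\text{ for all }A\in\mathcal D\}
\]
has dimension $N/m$. The space $h(W\otimes_K\R)$ contains $e_0$ and is $U$-invariant, so it contains $e_1$. Proposition~\ref{prop:height}(4) forces $m=1$. By the double centralizer theorem, $\mathfrak l$ generates the algebra $M_N(\Q)$. Thus $\mathfrak l'$ acts irreducibly on $\R^N$ and on its dual.

\emph{Step 3: each projection is onto.} The eigenvalues of $\mathrm{ad}A_w$ exceed $\nu$ on the off-diagonal part of the first column. They are less than $-\nu$ on the off-diagonal part of the first row, and they lie in $(-\nu,\nu)$ on the remaining entries. Accordingly, $\mathfrak l'=\mathfrak l_+\oplus\mathfrak l_-\oplus\mathfrak l_0$.

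The subspace $\R e_0+\mathfrak l_+e_0$ is $\mathfrak l'$-invariant. Indeed, $\mathfrak l_-$ maps $\R^N$ into $\R e_0$, products of two elements of $\mathfrak l_+$ vanish, and $\mathfrak l_0$ preserves $\R e_0$ and normalizes $\mathfrak l_+$. By irreducibility, $\mathfrak l_+$ is the full column. By duality, $\mathfrak l_-$ is the full row. These generate $\mathfrak{sl}_N$. So $\mathfrak h^w$ is a non-zero ideal, and $\mathfrak h^w=\mathfrak{sl}_N$.

\emph{Step 4: pairs of factors.} Let $w\neq w'$. By Goursat's lemma, the projection of $\mathrm{Ad}(\h)\mathfrak h_\R$ to these two factors is either everything or the graph of an automorphism $\Theta$ of $\mathfrak{sl}_N(\R)$. In the second case, Step~1 gives $\Theta(A_w)=A_{w'}$.

An automorphism of $\mathfrak{sl}_N$ preserves eigenvalues up to a common sign. Both $A_w$ and $A_{w'}$ have one negative eigenvalue and $n\geq2$ positive ones, so they have the same eigenvalues. Then $w'$ is a permutation of $w$, which is excluded.

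Finally, a subalgebra of a finite product of simple Lie algebras that maps onto every factor and every pair of factors is the whole product \cite{Rib}.
\end{proof}

\section{The Measure Excluded in One Window}\label{sec:window}

It remains to prove Proposition~\ref{prop:window}. It suffices to do so along a sequence of data with $\kappa\to0$ in which each $\xi^w$ converges, say to $\xi^w_\infty$. Fix $\delta>0$. We prove both inequalities with an error $O(\delta\kappa L)$.

\subsection{Renormalization}

For each weight, write $\kappa'=\kappa'_w$ and $t_0=(1-w_1)\log\kappa'$, and define
\[
D=\diag\big(1,\kappa'^{\,1-w_1},\kappa'^{\,-w_2},\dots,\kappa'^{\,-w_n}\big)\,g_{-t_0}\in G.
\]
The first two entries of $D$ are equal, so $D$ commutes with $u_r$. Moreover,
\[
D\,\Omega(\kappa',\xi)=\{(q,y_1,y'):(q,y_1/\kappa',y')\in\Omega(1,\xi)\},\qquad y'=(y_2,\dots,y_n).
\]
Put $\tilde h=Dh$. By Proposition~\ref{prop:height}(1) and \eqref{eq:L}, the tuple $\tilde\h$ satisfies $F_{L^2}(\tilde\h)\leq e^{o(L)}$. Passing from $h$ to $\tilde h$ shifts all times by $t_0=o(\sqrt L)$.

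We say that a primitive vector $v$ has \textbf{level} $j\in\Z$ if $j\leq t(\tilde hv)<j+1$. In that case
\[
g_ju_r\tilde hv=\big(q,\ qe^j(r-\rho_v),\ y'\big),
\]
where $q\in[1,e^\nu)$, $y'$ and the \textbf{center} $\rho_v$ do not depend on $r$. Let
\[
S(\xi)=\Omega(1,\xi)\cap\{1\leq q<e^\nu\}.
\]
This set is bounded, has null boundary, and has volume $2^n\nu$. The set $I_v=\{r\in\R:u_rhv\in\Omega(\kappa',\xi)\}$ satisfies
\begin{equation}\label{eq:Iv}
I_v\subset[\rho_v-2\kappa e^{-j},\rho_v+2\kappa e^{-j}],\qquad
|I_v|=\frac{\kappa'e^{-j}}q\int_\R\mathbf 1_{S(\xi)}(q,y_1,y')\,dy_1.
\end{equation}
For a function $\chi$ on $\R^N$ we write $\bar\chi(q,y')=\int\chi(q,y_1,y')\,dy_1$.

\subsection{The upper bound}

Fix a weight. Choose $\chi\in C_c(\{q>0\})$ with $\chi\geq0$ and $\int\chi\leq2^n\nu+\delta$, such that $\chi\geq1$ near the closure of $S(\xi_\infty)$. Choose $\phi\in C_c(\R)$ with $\phi\geq0$ and $\int\phi\leq1+\delta$, such that $\phi\geq1$ near $[0,1]$. Define
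\[
\Psi(q,y_1,y')=q^{-1}\bar\chi(q,y')\,\phi(-y_1/q),\qquad\text{so that}\qquad\int\Psi=\int\chi\int\phi.
\]
For $v$ of level $j$ we have
\[
(q,-q\rho_v,y')=\diag(1,e^{-j},1,\dots,1)\,g_j\tilde hv=e^{-j/N}c_{j/2}z_j\tilde hv.
\]
By \eqref{eq:Iv}, the sets $I_v$ of level $j$ that meet $[0,1]$ eventually have total length at most
\begin{equation}\label{eq:riemann}
\kappa'e^{-j}\sum_{v\text{ primitive}}\Psi\big(e^{-j/N}c_{j/2}z_j\tilde hv\big).
\end{equation}

The lattice in \eqref{eq:riemann} has covolume $e^{-j}$. By Proposition~\ref{prop:height}(3), its last minimum is at most $Ce^{-j/(2N)+o(L)}$. This tends to $0$ uniformly for $j\in[b_1L/2,2b_2L]$. So for each fixed $k\in\N$, the sum of $e^{-j}\Psi$ over $v\in k\Z^N$ is a Riemann sum, and it tends to $k^{-N}\int\Psi$.

Since $\Psi\geq0$, inclusion--exclusion over a large finite set of primes bounds \eqref{eq:riemann} by
\[
\kappa'\big(2^n\nu/\zeta(N)+O(\delta)\big).
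\]
Only $(b_2-b_1)L+o(L)$ levels contribute to $\E$. Summing over these levels and over the weights proves the upper bound.

\subsection{The lower bound}

Assume that $\W$ is separated. Let $\mathcal J$ be the set of integers in $[b_1L+\sqrt L,\,b_2L-\sqrt L]$. Then $I_v\cap[0,1]\subset\E$ for every $v$ of level $j\in\mathcal J$. We select a subfamily of these sets which has almost the full length and very small overlaps.

\emph{The test functions.} For each weight, choose a continuous $\chi$ with $0\leq\chi\leq1$ and $\int\chi\geq2^n\nu-\delta$, compactly supported in the interior of $S(\xi_\infty)$. Choose $\phi\in C_c((-1,1))$ with $\phi\geq0$ and $\int\phi=1$. Put $\psi^w(q,y_1,y')=\bar\chi(q,y')\phi(y_1)$. By \eqref{eq:Iv}, eventually every $v$ of level $j$ satisfies
\begin{equation}\label{eq:minorant}
|I_v|\geq\kappa'_w\int_\R\psi^w(g_ju_r\tilde h^wv)\,dr.
\end{equation}
Let $\hat\psi^w$ be the function on $X^{\W}$ that sums $\psi^w$ over the primitive vectors of the lattice with index $w$. By Siegel's formula \cite{Sie}, its Haar integral is $\zeta(N)^{-1}\int\chi$.

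Choose a compact set $\mathcal C\subset X^{\W}$ such that each $\hat\psi^w$ has integral at most $\delta$ outside the interior of $\mathcal C$. Fix a ball in $\R^N$ containing all vectors with $|q|\leq e$, $|y_1|\leq2e$ and $|y_i|\leq3$ for $i\geq2$. Let $N_0$ bound the total number of lattice vectors in this ball, for any tuple in $\mathcal C$. Choose $j_1\in\N$ with $N_0^2e^{-j_1}\leq\delta$, and put $A=10Ne^{j_1+1}$.

Let $\mathcal U\subset X^{\W}$ be the set of tuples with the following property: the ratios $y_1/q$ are pairwise distinct as $(q,y)$ runs over the primitive vectors, of all the lattices in the tuple, that have norm at most $A$ and $q\geq1$. The set $\mathcal U$ is open. It has full Haar measure, because each possible coincidence is a proper algebraic condition.

Choose a continuous $\vartheta$ with $0\leq\vartheta\leq1$, compactly supported in $\mathcal U\cap\mathrm{int}\,\mathcal C$, such that $\int\vartheta\hat\psi^w\geq\int\hat\psi^w-2\delta$ for all $w$. On the support of $\vartheta$, the above ratios differ pairwise by at least some $\delta_1>0$. None of these choices depends on $\kappa$.

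\emph{The total length.} Call a pair $(w,v)$ of level $j\in\mathcal J$ \textbf{selected} if there is $r_v\in[0,1]$ with
\[
\vartheta(g_ju_{r_v}\tilde\h)\,\psi^w(g_ju_{r_v}\tilde h^wv)>0.
\]
Then $|r_v-\rho_v|\leq e^{-j}$. By \eqref{eq:minorant} and Proposition~\ref{prop:equi}, eventually
\begin{equation}\label{eq:total}
\sum_{\text{selected}}|I_v|\geq\sum_w\kappa'_w\sum_{j\in\mathcal J}\int_0^1(\vartheta\hat\psi^w)(g_ju_r\tilde\h)\,dr\geq(b_2-b_1)L\,\gamma(\bk')-O(\delta\kappa L).
\end{equation}

\emph{Nearby levels.} Let $(w,v)\neq(w',v')$ be selected, of levels $j\leq j'\leq j+j_1$. Suppose that $I_v$ meets $I_{v'}$. Then $e^j|\rho_v-\rho_{v'}|\leq4\kappa$. In the tuple $g_ju_{r_v}\tilde\h$, the vectors corresponding to $v$ and $v'$ have first coordinate at least $1$ and norm at most $A$. Their ratios $y_1/q$ differ by $e^j|\rho_v-\rho_{v'}|$. This is impossible once $4\kappa<\delta_1$. So these sets are disjoint.

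\emph{Distant levels.} Here we use the overlap estimate familiar from ubiquitous systems \cite{BDV}. An interval of length $e^{-j}$ contains the centers of at most $N_0$ selected pairs of level $j$. To see this, apply $g_ju_{r_v}\tilde\h$ for one of these pairs. All the corresponding vectors then lie in the ball fixed above.

In particular, level $j$ has $O(N_0e^j)$ selected pairs. Fix one of them, and let $j'>j+j_1$. By \eqref{eq:Iv},
\[
\sum_{\text{selected of level }j'}|I_v\cap I_{v'}|\leq N_0(4\kappa e^{j'-j}+2)\cdot4\kappa e^{-j'}.
\]
Summing over $j'$, over the pairs of level $j$, and over $j$, we find that the overlaps have total length
\[
O\big(N_0^2\,\kappa L\,(\kappa L+e^{-j_1})\big)=O(\delta\kappa L),
\]
because $\kappa L\to0$.

The union of the selected sets has length $O(e^{-b_1L})=o(\kappa)$ outside $[0,1]$. The Bonferroni inequality and \eqref{eq:total} now give
\[
|\E|\geq(b_2-b_1)L\,\gamma(\bk')-O(\delta\kappa L).
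\]
This completes the proof of Proposition~\ref{prop:window}, and with it the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}. \qed

\section{Conclusions and Open Problems}

We close with two questions that the argument does not settle.

\subsection{Permuted Weights}

The hypothesis that $\W$ is separated was used only in Step~4 of the proof of Proposition~\ref{prop:equi}. For an arbitrary finite $\W$, Theorems~\ref{thm:A} and~\ref{thm:B}(i) still give the order of magnitude of the codimension. Up to a factor $1+o(1)$, it lies between the largest term of $\gamma(\bk)$ and the whole sum.

\begin{question}
Does Theorem~\ref{thm:B}(ii) hold for weights that differ by a permutation, such as $(1/3,2/3)$ and $(2/3,1/3)$?
\end{question}

\subsection{Lower Order Terms}

Our use of Ratner's theorem gives no rate for the error term in Theorem~\ref{thm:A}. Since the first order term does not depend on $M$, one may ask whether the same is true of the exact codimension.

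\begin{question}
Let $M\subset\R^n$ be nondegenerate, with $n$ and $w$ arbitrary. For small $\kappa$, does the codimension of $M\cap\Bad(w,\kappa)$ in $M$ equal the codimension of $\Bad(w,\kappa)$ in $\R^n$?
\end{question}

\begin{thebibliography}{BDV06}

\bibitem[BDV06]{BDV} V. Beresnevich, D. Dickinson and S. Velani, \emph{Measure theoretic laws for lim sup sets}, Mem. Amer. Math. Soc. \textbf{179} (2006).

\bibitem[Ber15]{Ber} V. Beresnevich, \emph{Badly approximable points on manifolds}, Invent. Math. \textbf{202} (2015).

\bibitem[BK15]{BK} R. Broderick and D. Kleinbock, \emph{Dimension estimates for sets of uniformly badly approximable systems of linear forms}, Int. J. Number Theory \textbf{11} (2015).

\bibitem[BNY22]{BNY} V. Beresnevich, E. Nesharim and L. Yang, \emph{Winning property of badly approximable points on curves}, Duke Math. J. \textbf{171} (2022).

\bibitem[BPV11]{BPV} D. Badziahin, A. Pollington and S. Velani, \emph{On a problem in simultaneous Diophantine approximation: Schmidt's conjecture}, Ann. of Math. \textbf{174} (2011).

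\bibitem[BV11]{BV11} D. Badziahin and S. Velani, \emph{Multiplicatively badly approximable numbers and generalised Cantor sets}, Adv. Math. \textbf{228} (2011).

\bibitem[BV14]{BV14} D. Badziahin and S. Velani, \emph{Badly approximable points on planar curves and a problem of Davenport}, Math. Ann. \textbf{359} (2014).

\bibitem[DS26]{DS} S. Datta and L. Shao, \emph{Hyperplane winning for bad in manifolds}, arXiv:2610.12037.

\bibitem[EMM98]{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998).

\bibitem[ES19]{ES} M. Einsiedler and R. Shi, \emph{Measure rigidity for solvable group actions in the space of lattices}, Monatsh. Math. \textbf{189} (2019).

\bibitem[Hen92]{Hen} D. Hensley, \emph{Continued fraction Cantor sets, Hausdorff dimension, and functional analysis}, J. Number Theory \textbf{40} (1992).

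\bibitem[Jar28]{Jar} V. Jarn\'ik, \emph{Zur metrischen Theorie der diophantischen Approximationen}, Prace Mat.-Fiz. \textbf{36} (1928/29).

\bibitem[Kha20]{Kha} O. Khalil, \emph{Bounded and divergent trajectories and expanding curves on homogeneous spaces}, Trans. Amer. Math. Soc. \textbf{373} (2020).

\bibitem[KM98]{KM} D. Kleinbock and G. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148} (1998).

\bibitem[KMi20]{KMi} D. Kleinbock and S. Mirzadeh, \emph{Dimension estimates for the set of points with non-dense orbit in homogeneous spaces}, Math. Z. \textbf{295} (2020).

\bibitem[Kur51]{Kur} J. Kurzweil, \emph{A contribution to the metric theory of diophantine approximations}, Czechoslovak Math. J. \textbf{1} (1951).

\bibitem[Mat95]{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

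\bibitem[Rat91]{Rat} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. \textbf{63} (1991).

\bibitem[Rib76]{Rib} K. Ribet, \emph{Galois action on division points of Abelian varieties with real multiplications}, Amer. J. Math. \textbf{98} (1976).

\bibitem[Sch67]{Sch} W. M. Schmidt, \emph{On heights of algebraic subspaces and diophantine approximations}, Ann. of Math. \textbf{85} (1967).

\bibitem[Sha91]{Sha} N. Shah, \emph{Uniformly distributed orbits of certain flows on homogeneous spaces}, Math. Ann. \textbf{289} (1991).

\bibitem[Sie45]{Sie} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. \textbf{46} (1945).

\bibitem[Sim18]{Sim} D. Simmons, \emph{A Hausdorff measure version of the Jarn\'ik--Schmidt theorem in Diophantine approximation}, Math. Proc. Cambridge Philos. Soc. \textbf{164} (2018).

\bibitem[SY24]{SY24} N. Shah and P. Yang, \emph{An upper bound of the Hausdorff dimension of singular vectors on affine subspaces}, Trans. Amer. Math. Soc. Ser. B \textbf{11} (2024).

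\bibitem[SY26]{SY26} N. Shah and P. Yang, \emph{Birkhoff genericity on affine subspaces in horospheres}, arXiv:2606.08199.

\bibitem[Wei15]{Wei} S. Weil, \emph{Jarn\'ik-type inequalities}, Proc. London Math. Soc. \textbf{110} (2015).

\bibitem[Yan19]{Yan} L. Yang, \emph{Badly approximable points on manifolds and unipotent orbits in homogeneous spaces}, Geom. Funct. Anal. \textbf{29} (2019).

\end{thebibliography}

\end{document}
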